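\documentclass{svjour3}
\smartqed
\usepackage{amsmath,amsfonts,amssymb,esint}

\begin{document}

\title{Optimal regularity for the Signorini problem under sharp hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We determine the sharp modulus of continuity for the gradient of solutions of the thin obstacle problem, in every dimension, in terms of a modulus $\omega$ for the coefficients, the normal to the hypersurface, the gradient of the obstacle and the right hand side. In particular, the optimal regularity $C^{1,1/2}$ holds for all such data if and only if $\int_0^1\omega(t)t^{-3/2}dt<\infty$. The coefficients may jump across the hypersurface, and for the tangential and conormal derivatives they need only be measurable in the transversal direction. We also obtain $C^{1,1/2}$ regularity for Lipschitz minimizers of general nonlinear elliptic functionals. The proofs rest on a discrete monotonicity formula which is stable under perturbations.
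\end{abstract}

\section{Introduction}

The subject of this note is the amount of regularity that the data of the thin obstacle problem must have for its solutions to be of class $C^{1,1/2}$. The question is local, and the data are
\begin{equation}
\begin{array}{rl}
\mbox{the energy} & \mathcal F(u)=\int_\Omega \frac12\, a\nabla u\cdot\nabla u+fu\,dx,\\[2pt]
\mbox{the hypersurface} & M=\{x_n=\psi(x')\}\subset\mathbb R^n,\quad n\ge2,\\[2pt]
\mbox{the obstacle} & \phi=\phi(x').
\end{array}
\end{equation}
A solution is a function $u\in H^1(\Omega)$ which minimizes $\mathcal F$, for its own boundary values, under the constraint $u\ge\phi$ on $M$. We put $y=x_n-\psi(x')$, regard all quantities as functions of $(x',y)$, and take for $\Omega$ the region $\{(x',y)\in B_1\}$. The two sides of $M$ correspond to the half balls $B_1^\pm$. Throughout, $a$ is symmetric and measurable, $\lambda I\le a\le\lambda^{-1}I$, and $|\nabla\psi|,|\nabla\phi|\le\lambda^{-1}$.

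A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. Our hypothesis is
\begin{equation}\label{H}
\begin{gathered}
|a(x',y)-a(z',y)|+|\nabla\psi(x')-\nabla\psi(z')|+|\nabla\phi(x')-\nabla\phi(z')|\le\omega(|x'-z'|),\\
r\Big(\fint_{B_r(x)}f^2\Big)^{1/2}\le\omega(r)\quad\mbox{whenever }B_r(x)\subset B_1.
\end{gathered}
\end{equation}
Nothing is assumed about the dependence of $a$ on $y$. Hence $\nabla u$ may be discontinuous even without an obstacle, and the natural object is the vector of tangential and conormal derivatives
$$V=\big(\nabla_{x'}u+u_{x_n}\nabla\psi,\ (-\nabla\psi,1)\cdot a\nabla u\big).$$

\begin{theorem}\label{main}
Assume (\ref{H}) with $\int_0^1\omega(t)t^{-1}dt<\infty$. Let $N=1+\|u-\phi\|_{L^2(\Omega)}$ and
$$\omega_*(r)=\int_0^r\frac{\omega(t)}t\,dt+r^{1/2}\Big(1+\int_r^1\frac{\omega(t)}{t^{3/2}}\,dt\Big).$$
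Then on each of $B_{1/2}^+$ and $B_{1/2}^-$ we have
$$|V|\le CN,\qquad |V(x)-V(z)|\le CN\omega_*(|x-z|),$$
where $C$ depends only on $n$, $\lambda$ and $\int_0^1\omega(t)t^{-1}dt$. If $a$ has modulus $O(\omega_*)$ on each side of $M$, then so does $\nabla u$. In particular, if
\begin{equation}\label{D}
\int_0^1\frac{\omega(t)}{t^{3/2}}\,dt<\infty
\end{equation}
and $a$ is $C^{0,1/2}$ on each side of $M$, then $u$ is $C^{1,1/2}$ on each side of $M$.
\end{theorem}

For no modulus $\omega$ can this be improved, and (\ref{D}) is needed for each of the data separately. Call $a=I$, $\psi=0$, $\phi=0$, $f=0$ the trivial data.

\begin{theorem}\label{sharp}
Let $\omega$ be any modulus and $n\ge2$.

(i) There are solutions $u_1,u_2$, with data that satisfy (\ref{H}) and are trivial except for the obstacle, and a constant $c>0$ such that
$$\operatorname{osc}_{B_r^+}\nabla u_1+\operatorname{osc}_{B_r^+}\nabla u_2\ge c\,\omega_*(r)\qquad(0<r\le1).$$
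This includes the case $\omega_*\equiv\infty$.

(ii) Suppose that (\ref{D}) fails. Then any one of $a,\psi,\phi,f$ can be chosen, the other three being trivial, so that (\ref{H}) holds, $a$ has modulus $\omega$ on each side of $M$, and some solution is not $C^{1,1/2}$ in $B_{1/2}^+$.
\end{theorem}

The linearization of a nonlinear problem has coefficients that jump across the contact set. Since our estimates allow such jumps, they also give the following.

\begin{theorem}\label{nonlin}
Let $\mathcal H(x,z,p)$ be of class $C^3$ with $D_p^2\mathcal H$ positive definite, let $M$ be smooth and let $\phi\in C^2$. Then every Lipschitz minimizer of $\int_\Omega\mathcal H(x,u,\nabla u)\,dx$ under the constraint $u\ge\phi$ on $M$ is locally $C^{1,1/2}$ on each side of $M$.
\end{theorem}

For the Laplacian and a hyperplane, $C^{1,\alpha}$ regularity is due to Caffarelli \cite{C79} and the exponent $1/2$ to Athanasopoulos and Caffarelli \cite{AC04}; see also \cite{CSS08}. Our starting point is the theorem of Guillen \cite{G09}, which gives $C^{1,1/2}$ for $M,\phi\in C^{1,\alpha}$ with $\alpha>1/2$, $a\in C^{1,\gamma}$ and H\"older continuous $f$. Lipschitz coefficients were treated by Garofalo and Smit Vega Garcia \cite{GS14}, and Sobolev coefficients by Koch, R\"uland and Shi \cite{KRS17}.

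The closest result is that of R\"uland and Shi \cite{RS17}. For $a\in C^{0,\alpha}(\Omega)$ and $M,\phi\in C^{1,\alpha}$ they prove $C^{1,\min(\alpha,1/2)}$ regularity if $\alpha\ne1/2$, and they observe a logarithmic loss at $\alpha=1/2$. Thus the threshold was known within the H\"older scale. What is new in Theorems \ref{main} and \ref{sharp} is the exact condition (\ref{D}), the exact modulus $\omega_*$, and the absence of any transversal regularity of $a$. For instance, $\omega(t)\sim t^{1/2}|\log t|^{-\rho}$ gives $C^{1,1/2}$ precisely when $\rho>1$.

In the setting of Theorem \ref{nonlin}, Di Fazio and Spadaro \cite{DFS} proved that $u$ is $C^1$ on each side, and we use their result. The optimal regularity was known for the area functional with a flat obstacle \cite{FS20}, and for the boundary problem with zero obstacle and a class of integrands $\mathcal H(\nabla u)$ \cite{AAS25}.

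Almgren's and Weiss's formulas do not seem to be available for our coefficients, and we replace them by a discrete monotonicity formula. Several ideas in its proof come from elsewhere. Linearization around the half-space solution is the method of Andersson \cite{An16}, also used in \cite{RS17}. Global solutions are classified through convexity and a boundary Harnack argument, as by Caffarelli, Ros-Oton and Serra \cite{CRS17}. The use of $V$ comes from the theory of linear laminates \cite{CKV86,D12}. Finally, Ros-Oton and Weidner \cite{RW24} discovered that symmetry and translation invariance force the optimal exponent even without homogeneity. They treat nonlocal operators and smooth obstacles, and Lemma \ref{profile}(a) below is a local counterpart of their theorem on one-dimensional solutions, with a different proof.

\section{General discussion}

From now on $x=(x',y)$ and $\Pi=\{y=0\}$. Directions parallel to $\Pi$ are called horizontal. Let $J$ be the Jacobian matrix of $(x',x_n)\mapsto(x',y)$, and put $U=u-\phi$, $\hat a=JaJ^T$, $\hat F=\hat a(\nabla\phi,0)$. Then $U\ge0$ on $\Pi$ and
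\begin{equation}\label{VI}
\int(\hat a\nabla U+\hat F)\cdot\nabla\eta+f\eta\ge0
\end{equation}
for every \emph{admissible} $\eta$, that is, every compactly supported $\eta\in H^1$ with $U+\eta\ge0$ on $\Pi$. Both $\hat a$ and $\hat F$ have modulus $C\omega$ in $x'$, and
$$V=\big(\nabla_{x'}U,\ (\hat a\nabla U+\hat F)_n\big).$$
In Section 5 we show that freezing $x'$ and changing variables reduces (\ref{VI}) to the following situation.

\begin{definition}
A \emph{model operator} is
$$L=\partial_{yy}+\sum_{i,j<n}b_{ij}(y)\partial_{ij}=\operatorname{div}(\mathbf b\nabla),\qquad\mathbf b=\operatorname{diag}(b,1),$$
with $b$ symmetric, measurable and uniformly elliptic on $\mathbb R$. A \emph{model solution} is a function $v\in H^1_{loc}$ with $v\ge0$ on $\Pi$ and $\int\mathbf b\nabla v\cdot\nabla\eta\ge0$ for all admissible $\eta$. Its contact set is $\Lambda(v)=\Pi\cap\{v=0\}$, and its free boundary $\Gamma(v)$ is the boundary of $\Lambda(v)$ relative to $\Pi$.
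\end{definition}

Constants are universal if they depend only on $n$ and the ellipticity, and $\approx$ denotes comparability with universal constants. The class of model operators is invariant under dilations and horizontal isometries. It is compact under weak-$*$ convergence of $b$, which we write $L_k\to L$. Adding a multiple of $y$ to a model solution gives another one. We use the norms
$$\|w\|_r=\Big(\fint_{B_r}w^2+r^2|\nabla w|^2\Big)^{1/2}.$$

If $Lw=0$ in $B_1$, then
\begin{equation}\label{lin}
\|D_{x'}^jw\|_{C^{1,1}(B_{1/2})}\le C_j\|w\|_{L^2(B_1)}\qquad(j\ge0).
\end{equation}
Indeed, all horizontal derivatives are solutions, hence locally bounded, and the equation then bounds their second derivatives in $y$. By odd reflection, (\ref{lin}) also holds in half balls when $w=0$ on $\Pi$.

We shall use one barrier. Fix a universal $K\ge\max(2,\operatorname{tr}b)$, let $\delta=(32K)^{-1/2}$, and set
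\begin{equation}\label{barrier}
\Theta=32r^{-2}\big(|x'-z'|^2-Ky^2\big),\qquad Q=\{|x'-z'|<r/4,\ |y|<\delta r\}.
\end{equation}
Then $L\Theta\le0$, $\Theta\ge0$ on $\Pi$, $\Theta\ge-1$ in $\overline Q$, and $\Theta\ge1$ on the lateral boundary of $Q$.

\begin{lemma}\label{basic}
Let $v$ be a model solution.

(a) If $Lw\le0$ and $w\ge0$ on $\Pi$, then $(v-w)^+$ is a subsolution. In particular, for two model solutions in $B_{2r}$,
$$\sup_{B_r}|v-w|+\|v-w\|_r\le C\Big(\fint_{B_{2r}}|v-w|^2\Big)^{1/2}.$$

(b) If $\|v\|_{L^2(B_1)}\le1$, then $\|v\|_{C^{0,1}(B_{1/2})}+\|v\|_{H^2(B_{1/2}^\pm)}\le C$ and $D^2_{x'}v\ge-C$ in $B_{1/2}$.

(c) If $L_k\to L$, a sequence of model solutions for $L_k$ which is bounded in $L^2(B_1)$ has a subsequence converging locally uniformly and in $H^1_{loc}$ to a model solution for $L$.

(d) If $v\le\alpha y-m|y|+\varepsilon$ in $B_r$ and $0<2\varepsilon\le m\delta r$, then $v=0$ on $\Pi\cap B_{r/4}$.
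\end{lemma}

\begin{proof}
(a) Let $0\le\chi\le1$ be a test function and $\eta=\chi\min((v-w)^+,\varepsilon)$. Since $-\eta$ is admissible, $\int\mathbf b\nabla(v-w)\cdot\nabla\eta\le0$. Discard the nonnegative term that does not contain $\nabla\chi$, divide by $\varepsilon$ and let $\varepsilon\to0$. The displayed estimate is the local maximum principle together with Caccioppoli's inequality.

(b) Comparing $v$ with $0$ and with its horizontal translates bounds $v$ and $\nabla_{x'}v$ locally in $L^\infty\cap H^1$. The equation gives the $H^2$ bound on each side. Next take $w=\frac12(v(\cdot+\xi)+v(\cdot-\xi))$ with $\xi$ horizontal. The subsolution $(v-w)^+$ is $O(|\xi|^2)$ locally in $L^2$, hence in $L^\infty$, so $D^2_{x'}v\ge-C$. As $Lv\le0$, it follows that $v_{yy}\le C$, and so $v_y$ is bounded as well.

(c) The convergence follows from (b). The conditions $v\ge0$ on $\Pi$, $Lv\le0$, and $Lv=0$ off $\Lambda(v)$ characterize model solutions and pass to the limit.

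(d) For $|z'|<r/4$ we have $v\le\alpha y+\varepsilon\Theta$ on $\partial Q$, hence in $Q$ by (a). Evaluate at $(z',0)$. \qed
\end{proof}

The remaining sections go as follows. Section 3 constructs the analogue of $\operatorname{Re}(x_1+i|y|)^{3/2}$ for a model operator. Section 4 shows by blowup that approximation by these functions improves near the free boundary. Section 5 turns this into a monotonicity formula. Theorems \ref{main} and \ref{nonlin} are proved in Section 6, and Theorem \ref{sharp} in Section 7.

\section{The slit plane}

Here $n=2$, $x=(s,y)$, $L=\partial_{yy}+\beta(y)\partial_{ss}$ and $S=\{s\le0,\ y=0\}$. A \emph{slit solution} is an $H^1_{loc}$ function which vanishes on $S$ and solves $Lw=0$ off $S$.

Halving the polar angle, with the radius unchanged, turns slit solutions into solutions of a uniformly elliptic divergence form equation in a half plane with zero boundary values. Positive solutions of such an equation satisfy the Carleson estimate and the boundary Harnack principle: near the boundary the quotient of two of them is comparable to its value at an interior point, and is H\"older continuous \cite{CFMS,DS20}. We use the following standard consequences. There is a slit solution $g$ in $\mathbb R^2$ which is positive off $S$, and it is unique up to a factor. With $\bar g(r)=\sup_{B_r}g$ we have $g(r,0)\approx\bar g(r)\approx\bar g(2r)$. Moreover, there is a universal $\gamma\in(0,1/4)$ such that every slit solution with $|w|\le1$ in $B_r$ satisfies, for some $\alpha$,
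\begin{equation}\label{BH}
|\alpha|\le\frac C{\bar g(r)},\qquad|w-\alpha g|\le C\Big(\frac{|x|}r\Big)^{2\gamma}\frac g{\bar g(r)}\quad\mbox{in }B_{r/2}.
\end{equation}

Although $g$ is not homogeneous, it has a normalization which is exactly invariant under scaling.

\begin{lemma}\label{profile}
One can normalize $g=g_\beta$ so that the following hold.

(a) $\bar g(r)\approx r^{1/2}$ for all $r>0$.

(b) There is a model solution $h=h_\beta$ in $\mathbb R^2$ with $h_s=g$, $\Lambda(h)=S$, $\nabla h(0)=0$ and $|D^2h|\le C|x|^{-1/2}$ off $S$. For $t>0$,
$$h(t,0)\approx t^{3/2},\qquad h_y(-t,0^-)-h_y(-t,0^+)\approx t^{1/2}.$$

(c) $h_{\beta(r\cdot)}=r^{-3/2}h_\beta(r\cdot)$. If $\beta_k\to\beta$ weakly-$*$, then $h_{\beta_k}\to h_\beta$ in $C^1_{loc}$ of each closed half plane $\{\pm y\ge0\}$.

(d) $|h_{\hat\beta}-h_\beta|\le C\|\hat\beta-\beta\|_\infty|x|^{3/2}$.
\end{lemma}

\begin{proof}
(a) The distribution $Lg$ is a nonnegative measure on $S$. It has no atom because $g\in H^1_{loc}$, and its density is $j(s)=g_y(s,0^+)-g_y(s,0^-)$. Its mass in $B_t$ is at most $C\bar g(t)$ by Caccioppoli's inequality. Comparing $g$ with $|y|$ by the boundary Harnack principle gives $j(s)\ge c\,\bar g(|s|)/|s|$. Therefore
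$$I(t):=\int_{-t}^0g(s+t,0)\,j(s)\,ds\approx\bar g(t)^2.$$
This is the analogue of Irwin's crack closure integral in fracture mechanics. We claim that it is linear in $t$.

Let $g^t(s,y)=g(s+t,y)$. Fix a cutoff $\chi$ supported in $B_3$ and equal to $1$ in $B_2$, and let $\chi_R=\chi(\cdot/R)$. Testing $Lg$ with $\chi_Rg^t$ and $Lg^t$ with $\chi_Rg$, we get for $R\ge t$
\begin{equation}\label{green}
I(t)=\mathcal B_R(g,g^t),\qquad\mathcal B_R(w,z):=\int(w\,\mathbf b\nabla z-z\,\mathbf b\nabla w)\cdot\nabla\chi_R.
\end{equation}
For fixed $t$ and large $R$, (\ref{lin}) shows that $z=g^t-tg^1-(1-t)g$ satisfies $|z|+R|\nabla z|\le C_t\bar g(R)R^{-2}$ on the support of $\nabla\chi_R$. Since $\mathcal B_R(g,g)=0$,
$$|I(t)-tI(1)|=|\mathcal B_R(g,z)|\le C_t\,\bar g(R)^2R^{-2}.$$
Now apply (\ref{BH}) to $w=y/R$ in $B_R$. Here $\alpha=0$, and evaluating at $(0,1)$ gives $\bar g(R)\le C\bar g(1)R^{1-2\gamma}$. Letting $R\to\infty$ proves the claim. We normalize $g$ by
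$$I(t)=t.$$

(b) The slit plane is simply connected, so there is $\tilde g$ with $\nabla\tilde g=(g_y,-\beta g_s)$. By (a) and (\ref{lin}), $|\nabla g|+|\nabla\tilde g|\le C|x|^{-1/2}$, and we may take $\tilde g(0)=0$. Define $h$ by $\nabla h=(g,\tilde g)$ and $h(0)=0$. Then $Lh=0$ off $S$, $h=0$ on both sides of $S$, $h(t,0)=\int_0^tg(s,0)\,ds$, and
$$h_y(-t,0^-)-h_y(-t,0^+)=\int_{-t}^0j\approx t^{1/2}.$$

(c) The identity $I(t)=t$ is preserved by $g\mapsto r^{-1/2}g(r\cdot)$. If $\beta_k\to\beta$, then by (\ref{lin}) and the bound on $\nabla g$, a subsequence of $g_{\beta_k}$ converges locally uniformly and in $H^1_{loc}$. The limit is a nonnegative slit solution, and it is normalized by (\ref{green}), so it is $g_\beta$. The gradients $\nabla h_{\beta_k}$ are locally bounded in $C^{1/2}$ on each half plane, and the relations defining $h$ pass to the limit.

(d) Let $\varepsilon=\|\hat\beta-\beta\|_\infty$, which we may assume small, and write $\hat g,\hat h$ for the functions associated with $\hat\beta$. The function
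$$d(R)=\inf_\alpha R^{-1/2}\|\nabla(\hat g-\alpha g)\|_{L^2(B_R)}$$
is bounded on $(0,\infty)$. Let $w$ be the slit solution for $\beta$ in $B_R$ with the boundary values of $\hat g$. The energy estimate gives $\|\nabla(w-\hat g)\|_{L^2(B_R)}\le C\varepsilon R^{1/2}$. Poincar\'e's inequality, (\ref{BH}) and Caccioppoli's inequality, applied to $w-\alpha g$, then give for small $\theta$
$$d(\theta R)\le C\theta^{2\gamma}d(R)+C\theta^{-1/2}\varepsilon.$$
Hence $\sup d\le C\varepsilon$. In particular $\|\hat g-\alpha g\|_{H^1(B_4)}\le C\varepsilon$ for some $\alpha>0$. Using (\ref{green}) with $t=R=1$ for both operators, we find $1=\alpha^2+O(\varepsilon)$. So we may take $\alpha=1$, and by scaling
$$\|D^2(\hat h-h)\|_{L^2(B_R^\pm)}\le C\varepsilon R^{1/2}\qquad\mbox{for all }R>0.$$
Since $\nabla(\hat h-h)(0)=0$, summing over dyadic radii shows that the averages of $\nabla(\hat h-h)$ on $B_R^\pm$ are $O(\varepsilon R^{1/2})$. The embedding $H^2\subset C^0$ concludes the proof. \qed
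\end{proof}

\begin{lemma}\label{expansion}
Let $w\in H^1\cap L^\infty$ near the origin vanish on $S$ and solve $Lw=\partial_sF_1+F_0$ off $S$, with $F_0,F_1$ bounded. Then $w=\alpha g+O(|x|^{1/2+\gamma})$ for some $\alpha$. If also $F_1=O(|x|^{1/2+\gamma})$, then there are $\alpha',\alpha''$ with
$$w=\alpha g+\alpha'y+\alpha''h+O(|x|^{3/2+\gamma}).$$
\end{lemma}

\begin{proof}
First let $w$ be a slit solution with $|w|\le1$ in $B_1$, and take $\alpha$ from (\ref{BH}). By (\ref{lin}), $z=\partial_s(w-\alpha g)$ satisfies $|z|+|x||\nabla z|\le C|x|^{-1/2+2\gamma}$ in $B_{1/3}$. We show that its singularity is removable.

Let $\hat z$ be the slit solution in $B_{1/4}$ with the boundary values of $z$. Given $\eta\in C_c^\infty(B_{1/4}\setminus S)$, solve $L\varphi=\eta$ in $H_0^1(B_{1/4}\setminus S)$. Near the origin $|\varphi|+|x||\nabla\varphi|=O(|x|^{1/2})$, by (\ref{BH}) and Lemma \ref{profile}(a). Green's identity with a cutoff at radius $\rho$ gives $\int(z-\hat z)\eta=O(\rho^{2\gamma})$. Hence $z=\hat z$.

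By (\ref{BH}) we now have $z=\alpha''g+O(|x|^{1/2+2\gamma})$. For $w_1=w-\alpha g-\alpha''h$, the equation and (\ref{lin}) give
$$|D^2w_1|\le C|\nabla\partial_sw_1|\le C|x|^{-1/2+2\gamma}\quad\mbox{off }S.$$
Integrating twice, $w_1=\alpha'y+O(|x|^{3/2+2\gamma})$. The coefficients and the implied constants are universally bounded. By scaling, this also shows that
\begin{equation}\label{coef}
|\alpha|r^{1/2}+|\alpha'|r+|\alpha''|r^{3/2}\le C\sup_{B_r}|\alpha g+\alpha'y+\alpha''h|.
\end{equation}

In general, let $\mu=1/2+\gamma$ and $X=\operatorname{span}(g)$ for the first assertion, and let $\mu=3/2+\gamma$ and $X=\operatorname{span}(g,y,h)$ for the second. In $B_r$, $w$ differs from a slit solution by at most $C(r\sup|F_1|+r^2\sup|F_0|)=O(r^\mu)$. Thus $d(r)=\inf_{P\in X}\sup_{B_r}|w-P|$ satisfies
$$d(\theta r)\le C\theta^{\mu+\gamma}d(r)+O(r^\mu),$$
and so $d(r)=O(r^\mu)$. By (\ref{coef}), the coefficients of the best approximations at dyadic radii converge at the rates required for the expansion. \qed
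\end{proof}

\section{Blowup estimates}

We return to $\mathbb R^n$. For a horizontal unit vector $e$, let $h_e=h_\beta$ with $\beta=be\cdot e$. A \emph{profile} is a model solution of the form
$$p=\kappa\,h_e(x'\cdot e-t,y)+\alpha y,\qquad\kappa>0,\quad t,\alpha\in\mathbb R,$$
and $\kappa(p)=\kappa$ is its \emph{intensity}. Let $\mathcal P_0$ be the span of $|y|$ and the affine functions, and put $\kappa=0$ on $\mathcal P_0$. Let $\mathcal P$ consist of $\mathcal P_0$ and all profiles. By Lemma \ref{profile}, the rescaling $p\mapsto r^{-3/2}p(r\cdot)$ preserves the intensity, and
\begin{equation}\label{taylor}
\inf_{\ell\in\mathcal P_0}\|p-\ell\|_r\le C\kappa(p)r^{3/2}.
\end{equation}
The goal of this section is the following estimate. It is essential that both of its conclusions are linear in $\varepsilon$.

\begin{theorem}\label{blowup}
There are universal $\delta_1,\theta_1,C_1>0$ with this property. Let $v\in H^1(B_1)$ be a model solution with $\Gamma(v)\cap B_{\delta_1}\ne\emptyset$, let $p\in\mathcal P$, and put $\varepsilon=\|v-p\|_1$. Then there are $\theta\in[\theta_1,1/2]$ and $q\in\mathcal P$ such that
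$$\kappa(q)\le\kappa(p)+C_1\varepsilon,\qquad\theta^{-3/2}\|v-q\|_\theta\le\varepsilon/2.$$
\end{theorem}

We need two lemmas. The first classifies global solutions, and the second treats the case where $\varepsilon$ is small compared with $\kappa(p)$. Write $D(v,r)=\inf_\alpha\|v-\alpha y\|_r$.

\begin{lemma}\label{liouville}
Let $v$ be a model solution in $\mathbb R^n$ with $v(0)=0$ and $\|v\|_R=O(R^{7/4})$ as $R\to\infty$. Then either $v$ is a profile, or $v=\alpha y-m|y|$ with $m\ge0$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(b) at large scales, $|\nabla v|=O(R^{3/4})$ in $B_R$ and $v$ is convex in $x'$. So $\Lambda=\Lambda(v)$ is convex. If $\Lambda=\Pi$, then (\ref{lin}) gives the second alternative. Otherwise translate so that $0\in\Gamma(v)$. As $R\to\infty$, the sets $R^{-1}\Lambda$ decrease to a convex cone $\mathcal C$.

\emph{Step 1: $\mathcal C$ has interior points in $\Pi$.} Suppose not, and fix a small $\theta$. Since $v$ is not a multiple of $y$, the growth bound provides $R_k\to\infty$ with $D(v,\theta R_k)\ge\theta^{15/8}D(v,R_k)>0$. Rescale $B_{R_k}$ to $B_1$, subtract the best multiple of $y$ and divide by $D(v,R_k)$. The resulting $v_k$ converge along a subsequence to some $v_\infty$. The measures $L_kv_k$ have locally bounded densities on $R_k^{-1}\Lambda$, whose area in $B_1$ tends to zero. Hence $v_\infty$ solves the limiting linear equation in $B_1$. It is nonnegative on $\Pi$ and vanishes at $0$, so (\ref{lin}) gives $\theta^{15/8}\le D(v_\infty,\theta)\le C\theta^2$. This is false for small $\theta$.

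\emph{Step 2: monotonicity.} If $-e\in\mathcal C$, convexity gives $v(\cdot-e)\le v$ on $\Pi$. The subsolution $(v(\cdot-e)-v)^+$ thus vanishes on $\Pi$ and is $O(R^{3/4})$ in $B_R$. Comparison with the solution of the Dirichlet problem in $B_R^\pm$ bounds it by $C|y|R^{-1/4}$ in $B_{R/2}$, so it is zero. Hence $\partial_ev\ge0$. Taking $-e_0$ in the interior of $\mathcal C$, we obtain
$$|\nabla_{x'}v|\le Cw_0,\qquad w_0:=\partial_{e_0}v.$$
Since $\Lambda\ne\Pi$, we have $w_0\not\equiv0$, and so $w_0>0$ off $\Lambda$.

There are arbitrarily large $r$ with $N_r:=\sup_{B_{2r}}w_0\le2\sup_{B_r}w_0$. By Lemma \ref{basic}(a), $w_0$ is a subsolution. So for these $r$ and any $\rho\in(0,1)$,
$$N_r\le C\Big(\fint_{B_{2r}}w_0^2\Big)^{1/2}\le C\rho^{1/2}N_r+C\sup_{B_{2r}\cap\{|y|\ge\rho r\}}w_0.$$
As $\Lambda$ lies in a half of $\Pi$, Harnack chains connect the two sides. Taking $\rho$ small, we get $N_r\le Cw_0(re_n)$.

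\emph{Step 3: reduction to the plane.} Let $e$ be horizontal, and suppose that the infimum $c_1$ of $\partial_ev/w_0$ off $\Lambda$ is smaller than its supremum $c_2$. The functions $\partial_ev-c_1w_0$ and $c_2w_0-\partial_ev$ are nonnegative and add up to $(c_2-c_1)w_0$. By Harnack's inequality one of them, say $w$, satisfies
$$w\ge2\tau N_r\quad\mbox{in }B_{2r}\cap\{|y|\ge\delta r\}$$
for a fixed $\tau>0$ and arbitrarily large $r$. For $z\in B_r$ with $|z_n|<\delta r$, consider $w-\tau w_0+\tau N_r\Theta$ with $\Theta$ as in (\ref{barrier}). This is a bounded supersolution in $Q\setminus\Lambda$. Its boundary values are nonnegative except possibly on $\Gamma(v)$, which has locally finite $(n-2)$-dimensional measure and so zero capacity. It is therefore nonnegative, and $\Theta(z)\le0$ gives $w(z)\ge\tau w_0(z)$. Thus $w\ge\tau w_0$ in $B_r$, hence everywhere. This contradicts the definition of $c_1$ or $c_2$.

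All horizontal derivatives are therefore multiples of $w_0$. So $v=\bar v(x'\cdot e,y)$ for some unit vector $e$, and $\bar v_s$ is a positive slit solution. By uniqueness $\bar v_s=\kappa g$. Then $\bar v-\kappa h_e$ depends only on $y$, and the equation makes it a multiple of $y$. \qed
\end{proof}

\begin{lemma}\label{flat}
There are universal $\delta_0,\theta_0,C_0>0$, with $C_0\delta_0\le1/2$, such that the following holds. Let $v$ be a model solution in $B_1$ with $\Gamma(v)\cap B_{\delta_0}\ne\emptyset$, and let $p$ be a profile with $\varepsilon=\|v-p\|_1\le\delta_0\kappa(p)$. Then there are $\theta\in[\theta_0,1/2]$ and a profile $q$ with
$$|\kappa(q)-\kappa(p)|\le C_0\varepsilon,\qquad\theta^{-3/2}\|v-q\|_\theta\le\varepsilon/2.$$
\end{lemma}

\begin{proof}
The condition $C_0\delta_0\le1/2$ can be arranged at the end by decreasing $\delta_0$. Suppose that $v_k,p_k,L_k$ violate the rest of the statement with $\delta_0=\theta_0=1/k$ and $C_0=k$. We may assume that $L_k\to L$ and
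$$\|v_k-p_k\|_1=1,\qquad p_k=\kappa_kh_k(x_1-t_k,y),\qquad\kappa_k\to\infty,$$
where $h_k$ is the function $h_{e_1}$ for $L_k$. Let $h$ be the same function for $L$, and $g=h_s$. By Lemma \ref{basic}(a), $|v_k-p_k|\le C$ in $B_{1/2}$.

\emph{Step 1: $t_k\to0$.} Take $z_k\in\Gamma(v_k)$ with $z_k\to0$, and let $d_k=z_k\cdot e_1-t_k$. If $d_k\ge0$, then $\kappa_kd_k^{3/2}\le Cp_k(z_k)\le C$. If $d_k<0$, let $r=c'\min(|d_k|,1)$ with $c'$ small. By Lemma \ref{profile}(b), in $B_r(z_k)$,
$$v_k\le\alpha_ky-c\kappa_k|d_k|^{1/2}|y|+C\kappa_k|d_k|^{-1/2}r^2+C.$$
Since $z_k\in\Gamma(v_k)$, Lemma \ref{basic}(d) forces $\kappa_k|d_k|^{1/2}r\le C$. In both cases $d_k\to0$. We translate so that $t_k=0$, which moves the center of the balls in the statement by $o(1)$.

\emph{Step 2: the linearized problem.} Along a subsequence, $v_k-p_k\to w$ weakly in $H^1(B_{1/2})$ and strongly in $L^2$. Also $v_k/\kappa_k\to h(x_1,y)$ uniformly. So for large $k$, $v_k>0$ on compact subsets of $\Pi\cap\{x_1>0\}$ and, by Lemma \ref{basic}(d), $v_k=0$ on compact subsets of $\Pi\cap\{x_1<0\}$. Hence
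\begin{equation}\label{linearized}
w=0\ \mbox{ on }\Pi\cap\{x_1\le0\},\qquad Lw=0\ \mbox{ elsewhere}.
\end{equation}

Rotating the profile produces further solutions. Write $x'=(x_1,x'')$. Given a horizontal $\xi\perp e_1$, let $\nu_k$ be the unit vector in the direction $e_1+\xi/\kappa_k$, and let $\hat h_k$ be the function $h_{\nu_k}$ for $L_k$. By Lemma \ref{profile}(d), $\kappa_k(\hat h_k-h_k)$ is locally bounded. By Lemmas \ref{profile}(c) and \ref{basic}(a), along a subsequence,
\begin{equation}\label{rotation}
\kappa_k\hat h_k(x'\cdot\nu_k,y)-p_k\to Z=(\xi\cdot x')\,g(x_1,y)+\zeta(x_1,y)
\end{equation}
in $L^2_{loc}$ and weakly in $H^1_{loc}$, for some function $\zeta$. As before, $Z$ solves (\ref{linearized}).

\emph{Step 3: expansion of $w$.} By difference quotients, all $x''$-derivatives of a solution $z$ of (\ref{linearized}) are again solutions, and lie locally in $H^1\cap L^\infty$. We may therefore restrict $z$ to $x''=0$. The restriction solves the equation of Lemma \ref{expansion} with $\beta=b_{11}$ and
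$$F_1=-2\sum_{1<j<n}b_{1j}\partial_jz,\qquad F_0=-\sum_{1<i,j<n}b_{ij}\partial_{ij}z.$$
Taking $z=\partial_jw$, we find numbers $\xi_j$, $1<j<n$, with $\partial_jw=\xi_jg+O(|x|^{1/2+\gamma})$ on $x''=0$. Use this $\xi$ in (\ref{rotation}). Then $\nabla_{x''}(w-Z)=O(|x|^{1/2+\gamma})$ on $x''=0$, and the second part of Lemma \ref{expansion} applies to $z=w-Z$. With Taylor's formula in $x''$ it gives
$$w=Z+\alpha g+\alpha'y+\alpha''h+O(|x|^{3/2+\gamma}).$$

The profiles
$$q_k=(\kappa_k+\alpha'')\,\hat h_k(x'\cdot\nu_k+\alpha/\kappa_k,\,y)+\alpha'y$$
satisfy $q_k-p_k\to Z+\alpha g+\alpha'y+\alpha''h$ in $L^2_{loc}$. So for small $\theta$
$$\lim_k\Big(\fint_{B_{3\theta}}|v_k-q_k|^2\Big)^{1/2}=O(\theta^{3/2+\gamma}).$$
By Lemma \ref{basic}(a), $q_k$ has both required properties when $\theta$ is small and fixed and $k$ is large. This is a contradiction. \qed
\end{proof}

\begin{proof}[of Theorem \ref{blowup}]
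We first show that every model solution $v$ in $B_1$ satisfies
\begin{equation}\label{qual}
\liminf_{r\to0}\ \inf_{q\in\mathcal P}r^{-3/2}\|v-q\|_r=0.
\end{equation}
This follows from (\ref{lin}) if $0\notin\Gamma(v)$, and it is clear if $r^{-7/4}D(v,r)$ is bounded on $(0,1/2]$. Otherwise let $r_k$ maximize this quantity on $[1/k,1/2]$. Then $r_k\to0$ and $D(v,Rr_k)\le R^{7/4}D(v,r_k)$ for $1\le R\le1/(2r_k)$. With the optimal $\alpha_k$, put
$$v_k=\frac{v(r_k\,\cdot)-\alpha_kr_ky}{D(v,r_k)}.$$
Comparing the optimal multiples of $y$ at dyadic radii gives $\|v_k\|_R\le CR^{7/4}$ in the same range. A subsequence converges to a global model solution $v_\infty$ with $D(v_\infty,1)=1$. Since $0\in\Gamma(v_k)$, Lemma \ref{basic}(d) excludes $v_\infty=\alpha y-m|y|$ with $m>0$. By Lemma \ref{liouville}, $v_\infty$ is a profile.

By Lemma \ref{profile}(c), some $v_k$ then satisfies the hypotheses of Lemma \ref{flat}. These hypotheses persist after applying the lemma and rescaling, because $\varepsilon/2\le\delta_0\kappa(p)/2\le\delta_0\kappa(q)$. Iteration proves (\ref{qual}).

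Now suppose that $v_k,p_k,L_k$ violate the theorem with $\delta_1=\theta_1=1/k$ and $C_1=k$. Normalize so that $\|v_k-p_k\|_1=1$, $\|v_k\|_1=D(v_k,1)$ and $L_k\to L$. Lemma \ref{flat} shows that $\kappa(p_k)\le1/\delta_0$ for large $k$. By (\ref{taylor}), $v_k$ stays at bounded distance from $\mathcal P_0$.

If $\|v_k\|_1$ were unbounded, a subsequence of $v_k/\|v_k\|_1$ would converge in $H^1(B_1)$ to a model solution $\ell\in\mathcal P_0$ with $\ell(0)=0$ and $D(\ell,1)=1$. Then $\ell=\alpha y-m|y|$ with $m>0$, which Lemma \ref{basic}(d) again excludes. So a subsequence of $v_k$ converges to a model solution $v$. By (\ref{qual}) there are $\theta\le1/2$ and $q\in\mathcal P$ with $\theta^{-3/2}\|v-q\|_\theta<1/2$. Let $q_k$ be the function for $L_k$ with the same parameters as $q$. For large $k$ it satisfies the conclusion of the theorem, a contradiction. \qed
\end{proof}

\section{Monotonicity formula}

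Fix a model operator. For $W\in H^1(B_r)$ define
$$\Phi(W,r)=\inf_{p\in\mathcal P}\Big\{\frac{\kappa(p)}{2C_1}+r^{-3/2}\|W-p\|_r\Big\}.$$
For a vector field $Y$, let $E(Y,r)=\inf_\xi(\fint_{B_r}|Y-\xi|^2)^{1/2}$, where $\xi$ ranges over the fields that are constant on each side of $\Pi$. Then
\begin{equation}\label{equiv}
\Phi(W,r)\approx r^{-3/2}\inf_{\ell\in\mathcal P_0}\|W-\ell\|_r\approx r^{-1/2}E(\nabla W,r).
\end{equation}
The first equivalence follows from (\ref{taylor}). For the second, Poincar\'e's inequality gives an affine approximation on each half ball, and the trace inequality bounds their difference on $\Pi$. Thus $\Phi$ is equivalent to the Campanato quantity that measures $C^{1,1/2}$ regularity. Its advantage is that it passes from one scale to the next with constant exactly one.

\begin{theorem}[Monotonicity formula]\label{mono}
Let $W\in H^1(B_r)$ satisfy $W\ge0$ on $\Pi$ and
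$$\int(\mathbf b\nabla W+T)\cdot\nabla\eta+f\eta\ge0$$
for all admissible $\eta$. Put $\mathcal R(r)=(\fint_{B_r}|T|^2+r^2f^2)^{1/2}$. Then, with universal $\theta_*,C>0$,
$$\inf_{\theta_*\le\theta\le1/2}\Phi(W,\theta r)\le\Phi(W,r)+Cr^{-1/2}\mathcal R(r).$$
\end{theorem}

\begin{proof}
By scaling take $r=1$. Let $v$ be the model solution with the boundary values of $W$. Testing both inequalities with the difference gives $\|W-v\|_1\le C\mathcal R(1)$. Since $|\Phi(W,\theta)-\Phi(v,\theta)|\le\theta^{-3/2}\|W-v\|_\theta$, it suffices to prove the inequality for $v$, with no error term.

Let $p\in\mathcal P$ and $\varepsilon=\|v-p\|_1$. We must find $\theta\in[\theta_*,1/2]$ with
\begin{equation}\label{goal}
\Phi(v,\theta)\le\frac{\kappa(p)}{2C_1}+\varepsilon.
\end{equation}
If $\Gamma(v)$ meets $B_{\delta_1}$, this is Theorem \ref{blowup}. Otherwise either $Lv=0$ in $B_{\delta_1}$, or $v=0$ on $\Pi\cap B_{\delta_1}$. By (\ref{taylor}) there is $\ell\in\mathcal P_0$ with $\|v-\ell\|_1\le C(\kappa(p)+\varepsilon)$. In the first case, testing $L(\ell-v)$ with a cutoff bounds the coefficient of $|y|$ in $\ell$ by $C\|v-\ell\|_1$. In the second, the trace inequality bounds $\ell|_\Pi$ in the same way. So we may assume that $\ell$ solves the same linear problem as $v$ in $B_{\delta_1}$. Applying (\ref{lin}) to $v-\ell$, we get $\Phi(v,\theta)\le C\theta^{1/2}(\kappa(p)+\varepsilon)$ for $\theta\le\delta_1/2$. A small universal $\theta$ gives (\ref{goal}). \qed
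\end{proof}

We shall use the formula in the following integrated form, in which $E$ and $\mathcal R$ are computed on balls centered at $x_0$.

\begin{corollary}\label{decay}
Let $A(y)$ be symmetric, measurable and uniformly elliptic, and let $F(y)$ be bounded. Suppose that either $x_0\in\Pi$ or $B_{r_0}(x_0)\cap\Pi=\emptyset$. Let $U\in H^1(B_{r_0}(x_0))$ satisfy $U\ge0$ on $\Pi$ and
$$\int(A\nabla U+F+T)\cdot\nabla\eta+f\eta\ge0$$
for all admissible $\eta$. Then $V_0=(\nabla_{x'}U,(A\nabla U+F)_n)$ satisfies, for $0<r\le r_0$,
\begin{equation}\label{int}
\frac{E(V_0,r)}{r^{1/2}}\le C\,\frac{E(V_0,r_0)}{r_0^{1/2}}+C\int_r^{r_0}\frac{\mathcal R(t)}{t^{3/2}}\,dt.
\end{equation}
\end{corollary}

\begin{proof}
Suppose first that $A=\mathbf b$, $F=0$ and $x_0=0$. Starting from $r_1=r_0/2$, Theorem \ref{mono} gives radii $r_{j+1}\in[\theta_*r_j,r_j/2]$ such that, up to an arbitrarily small error,
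$$\Phi(U,r_j)\le\Phi(U,r_1)+C\sum_{1\le i<j}r_i^{-1/2}\mathcal R(r_i).$$
The intervals $(r_i,2r_i)$ are disjoint, and $\mathcal R(r_i)\le C\mathcal R(t)$ on them. So (\ref{int}) follows from (\ref{equiv}). If the ball misses $\Pi$ there is no constraint. Then Theorem \ref{mono} holds by (\ref{lin}) with $\mathcal P$ replaced by the affine functions, and the same argument applies.

In general, let $x_0=(x_0',y_0)$, $A'=(A_{ij})_{i,j<n}$ and $d=(A_{in})_{i<n}$. Put $\zeta(y)=\int_{y_0}^yF_n/A_{nn}$. The field $F-\zeta'Ae_n$ is horizontal and depends only on $y$, so it is divergence free. Replacing $U$ by $U+\zeta$ therefore removes $F$. Now set
$$X'=x'-x_0'-\int_{y_0}^y\frac d{A_{nn}},\qquad X_n=\int_{y_0}^y\frac1{A_{nn}},\qquad W(X)=U(x)+\zeta(y).$$
This change of variables is bi-Lipschitz, and it preserves $\Pi$ when $y_0=0$. One computes $\nabla_XW=V_0$ and
$$A\nabla(U+\zeta)\cdot\nabla\eta\,dx=\mathbf b\nabla_XW\cdot\nabla_X\eta\,dX,\qquad b=A_{nn}A'-d\otimes d.$$
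This is a model operator. Balls in the two coordinate systems are comparable, as are the sizes of $T$ and $f$, and (\ref{int}) is trivial when $r\approx r_0$. So the general case follows from the first. \qed
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{nonlin}}

\begin{proof}[of Theorem \ref{main}]
Let
$$\sigma(r)=r^{1/2}\Big(1+\int_r^1\omega(t)t^{-3/2}dt\Big).$$
For $r\le1/2$ we have $\omega(r)\le C\sigma(r)$ and $\sigma(2r)\le2\sigma(r)$. Testing (\ref{VI}) with $-\chi^2U$, for a cutoff $\chi$, gives $\|\nabla U\|_{L^2(B_{3/4})}\le CN$.

Take a ball $B_{r_0}(x_0)\subset B_{3/4}$ as in Corollary \ref{decay}, with $r_0\le1/4$. We apply the corollary with
$$A(y)=\hat a(x_0',y),\qquad F(y)=\hat F(x_0',y),\qquad T=(\hat a-A)\nabla U+\hat F-F.$$
Let $G(r)=1+(\fint_{B_r(x_0)}|\nabla U|^2)^{1/2}$, so that $\mathcal R(r)\le C\omega(r)G(r)$. Note that $1+|\nabla U|\approx1+|V_0|$. Comparing the averages of $V_0$ at dyadic radii, and then using (\ref{int}) and Fubini's theorem, we get
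$$G(r)\le CG(r_0)+C\int_r^{r_0}E(V_0,t)\frac{dt}t\le CG(r_0)+C\int_r^{r_0}\omega(t)G(t)\frac{dt}t.$$
By Gronwall's lemma $G(r)\le CG(r_0)$. We insert this in (\ref{int}) and use $|V-V_0|\le|T|$. The conclusion is that if
\begin{equation}\label{camp}
G(r)\le CN,\qquad E(V,r)\le CN\sigma(r)
\end{equation}
holds for $r=r_0$, then it holds, with a larger constant, for all $r\le r_0$.

Taking $r_0=1/4$ gives (\ref{camp}) for $x_0\in\Pi\cap B_{1/2}$ and $r\le1/4$. Now let $x_0=(x_0',y_0)\in B_{1/2}^+$. For $y_0\le r\le1/8$ the ball $B_r(x_0)$ lies in $B_{2r}(x_0',0)$, where the estimate is known. In particular (\ref{camp}) holds at $x_0$ for $r_0=\min(y_0,1/8)$, trivially so if $y_0>1/8$, and hence for all smaller radii. Therefore $|V|\le CN$ and
$$\inf_{\xi\in\mathbb R^n}\Big(\fint_{B_r(x_0)\cap\{y>0\}}|V-\xi|^2\Big)^{1/2}\le CN\sigma(r)\qquad(x_0\in B_{1/2}^+,\ r\le1/8).$$
By the usual summation over dyadic balls, the modulus of continuity of $V$ in $B_{1/2}^+$ is at most
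$$CN\int_0^r\sigma(t)\frac{dt}t=2CN\omega_*(r).$$
The lower half ball is treated in the same way.

Finally, $\nabla u$ is a smooth function of $V$, $a$ and $\nabla\psi$, and $\omega\le\omega_*$. Under (\ref{D}) we have $\omega_*(r)\le r^{1/2}(1+\int_0^1\omega(t)t^{-3/2}dt)$. This proves the remaining assertions. \qed
\end{proof}

\begin{proof}[of Theorem \ref{nonlin}]
By \cite[Theorem 1.1(i)]{DFS}, a Lipschitz solution of a quasilinear elliptic variational inequality with $C^1$ structure functions and a $C^2$ obstacle on a smooth hypersurface is $C^1$ up to the hypersurface from each side. This applies to $u$. After flattening, $U=u-\phi$ satisfies
$$\int\mathbf a(x,\nabla U)\cdot\nabla\eta+f\eta\ge0$$
for all admissible $\eta$. Here $f$ is bounded. For bounded $p$, the field $\mathbf a(x,p)$ is Lipschitz in $x$ and $C^2$ in $p$, and $D_p\mathbf a$ is symmetric and uniformly elliptic. We work in a compact subset of the domain, on balls as in Corollary \ref{decay}.

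Let $\xi$ be a field which is constant on each side of $\Pi$, with $|\xi|\le\|\nabla U\|_\infty$. The corollary applies with
$$A=D_p\mathbf a(x_0,\xi),\qquad F=\mathbf a(x_0,\xi)-A\xi,\qquad|T|\le C\big(|x-x_0|+|\nabla U-\xi|^2\big).$$
On each side $V_0$ is an invertible affine function of $\nabla U$. So $E(V_0,r)$ is comparable to $E(r):=E(\nabla U,r)$, uniformly in $\xi$.

First let $\xi$ be the average of $\nabla U$ on each side of $\Pi$ in $B_r(x_0)$. By the one-sided continuity of $\nabla U$, we have $\mathcal R(r)\le Cr+o(1)E(r)$ as $r\to0$, uniformly in $x_0$. Hence
$$E(\theta r)\le\big(C\theta^{1/2}+C_\theta\,o(1)\big)E(r)+C_\theta r\le\tfrac12\theta^{1/3}E(r)+C_\theta r$$
for a small fixed $\theta$ and all small $r$. We iterate this at points of $\Pi$ and then at the other points, as in the previous proof. It follows that $U$ is $C^{1,1/3}$ on each side.

Now let $\xi$ be given by the one-sided values of $\nabla U$ at $x_0$. Then $\mathcal R(t)\le Ct^{2/3}$, so the integral in (\ref{int}) is bounded. We obtain $E(r)\le Cr^{1/2}$, again first at points of $\Pi$ and then elsewhere. This is the $C^{1,1/2}$ estimate. \qed
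\end{proof}

\begin{remark}
Theorem \ref{main} includes the boundary Signorini problem, posed on one side of $M$. The even extension in $y$ solves an interior problem whose coefficients $\hat a_{in}$, $i<n$, are odd in $y$, and (\ref{H}) allows this.
\end{remark}

\section{Proof of Theorem \ref{sharp}}

It suffices to work in the plane, with $z=s+iy$, and to extend the examples constantly in the other variables. It also suffices to obtain (\ref{H}) with $C\omega$, since we can start from a small multiple of $\omega$. We may take $\omega$ constant on $[1,\infty)$. By concavity,
$$\omega(t)=\int\min(t/\tau,1)\,d\mu(\tau)$$
for a positive measure $\mu$ on $(0,1]$ of mass $\omega(1)$.

\medskip\noindent\emph{The obstacle.} In the upper half plane let
$$G_1(z)=\int\frac{\sqrt z}{\sqrt z+\sqrt\tau}\,d\mu(\tau),\qquad G_2(z)=i\int\log\frac2{\tau-iz}\,d\mu(\tau).$$
Let $u_j$ be the function, even in $y$, with $u_j(0)=0$ and $\partial_su_j-i\partial_yu_j=G_j$ for $y>0$. Both belong to $H^1(B_1)$, since $|G_1|\le\omega(1)$ and $|G_2|\le C\log(4/|z|)$.

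For $t>0$, $G_1(t)$ is real and positive, and
$$G_1(-t)=\int\frac{t+i\sqrt{t\tau}}{t+\tau}\,d\mu(\tau).$$
Thus $u_1$ is superharmonic, harmonic off $S$, and positive on the positive axis. It is a solution for the obstacle $\phi_1$ equal to $u_1(s,0)$ for $s\le0$ and to $0$ for $s\ge0$. The function $\phi_1'(-t)$ is concave in $t\ge0$ and lies between $\omega(t)/2$ and $\omega(t)$, so $\phi_1'$ has modulus $\omega$. Moreover $\nabla u_1(0)=0$ and
\begin{equation}\label{lower}
\partial_su_1(r,0)\ge\frac12\int\min\big(\sqrt{r/\tau},1\big)\,d\mu(\tau)\ge\frac{\sqrt r}8\int_r^\infty\frac{\omega(t)}{t^{3/2}}\,dt\ge c\,\sigma(r).
\end{equation}

Since $\operatorname{Im}G_2\ge0$ in $B_1^+$, $u_2$ is superharmonic in $B_1$. So it is a solution for the obstacle $\phi_2=u_2(\cdot,0)$. The derivative $\phi_2'(s)=-\int\arctan(s/\tau)\,d\mu$ has modulus $\pi\omega$, and for $0<\rho<r$
$$|G_2(i\rho)-G_2(ir)|=\int\log\frac{\tau+r}{\tau+\rho}\,d\mu(\tau)\ge\frac12\int_\rho^r\frac{\omega(t)}t\,dt.$$
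Together with (\ref{lower}), this proves (i).

From now on (\ref{D}) fails. Then (\ref{lower}) shows that $u_1$ is not $C^{1,1/2}$, which is (ii) for the obstacle.

\medskip\noindent\emph{The coefficients.} Take $\omega(1)$ small, and put
$$u=y+u_1-\phi_1(s),\qquad a=I+\phi_1'(s)\begin{pmatrix}0&1/u_y\\1/u_y&-u_s/u_y^2\end{pmatrix}.$$
Then $a$ is symmetric and elliptic, and $a\nabla u=\nabla(y+u_1)$. So $u$ is a solution with zero obstacle, and by (\ref{lower}) it is not $C^{1,1/2}$. Since $|G_1'(z)|\le\omega(1)/|z|$, two points $x,\bar x$ on the same side and at distance $d$ satisfy
$$|a(x)-a(\bar x)|\le C\omega(d)+C\omega(|x|)\min(1,d/|x|)\le C\omega(d).$$

\medskip\noindent\emph{The right hand side.} Let $d_k=\omega(2^{-k})-\omega(2^{-k-1})$. Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
$$u=\operatorname{Re}(s+i|y|)^{3/2}\sum_{k\ge0}2^{k/2}d_k\,\chi(2^k|x|).$$
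This is a Lipschitz solution with zero obstacle, if $f$ is defined as $\Delta u$ off $S$. We have $|f|\le C2^kd_k$ for $2^{-k-1}\le|x|\le2^{-k}$. Hence $\int_{B_r}f^2\le C\omega(r)^2$ and $|f|\le C\omega(|x|)/|x|$, and these two bounds give (\ref{H}). But $\sum2^{k/2}d_k\ge c\sum2^{k/2}\omega(2^{-k})=\infty$, so $r^{-3/2}u(r,0)\to\infty$, while $u=0$ on $S$. Thus $u$ is not $C^{1,1/2}$.

\medskip\noindent\emph{The hypersurface.} Replace $\omega$ by $\varepsilon\min(\omega(t),\sqrt t,1)$ with $\varepsilon$ small, for which (\ref{D}) still fails. Let $\psi=-\phi_1$, $\Sigma=M\cap\{s\le0\}$ and $\mathcal D=B_1\setminus\Sigma$, now in Cartesian coordinates. We have $|\psi^{(j)}(s)|\le C_j\varepsilon|s|^{3/2-j}$. Hence $\sqrt z$ maps $\mathcal D$ onto a domain which is $C^{1,1}$ near the origin, uniformly in $\varepsilon$.

Let $H$ be the bounded harmonic function in $\mathcal D$ equal to $\arctan\phi_1'$ on $\Sigma$ and to $1$ on $\partial B_1$. We claim that near the origin its inner normal derivative is positive on both sides of $\Sigma$. Write $H=H_0+H_1$, where $H_0$ is the harmonic measure of $\partial B_1$. By Hopf's lemma in the $\sqrt z$ plane, the normal derivative of $H_0$ is at least $c|x|^{-1/2}$. On either side of $\Sigma$ in $B_{|x|/2}(x)$, $H_1$ lies above the harmonic function with the same data on $\Sigma$ and zero data elsewhere. So the normal derivative of $H_1$ is at least $-C\varepsilon|x|^{-1/2}$, and the claim follows.

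In the $\sqrt z$ plane the data are Lipschitz near the origin. Thus $H=O(|x|^{1/4})$ and, by rescaled Schauder estimates, $\nabla H=O(|x|^{-3/4})$. So $H$ has a harmonic conjugate $\tilde H$ with $\tilde H(0)=0$. By the claim and the Cauchy--Riemann equations, near the origin $\tilde H>0$ on the upper side of $\Sigma$ and $\tilde H<0$ on the lower side. Define
$$u=\operatorname{Im}\int_0^ze^{-\tilde H+iH}\,dz.$$
The unit tangent to $\Sigma$ is $e^{-iH}$, so $u=0$ on both sides of $\Sigma$. The upward normal derivative of $u$ there is $e^{-\tilde H}$, which is smaller above than below. So $u$ is superharmonic near the origin. On the rest of $M$, which is the positive axis, $u_s=e^{-\tilde H}\sin H>0$. Hence $u$ is a solution with zero obstacle near the origin.

The lower bound for the Poisson kernel of a $C^{1,1}$ domain gives, for small $r$,
$$u_s(r,0)\ge cH(r,0)\ge c\sqrt r\int_r^{c}\frac{\omega(t)}{t^{3/2}}\,dt,$$
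while $u_s(0)=0$. So $u$ is not $C^{1,1/2}$. A dilation, which preserves (\ref{H}), makes it a solution in all of $\Omega$. This completes the proof of Theorem \ref{sharp}. \qed

\end{document}
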